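\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{RMK}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Int}{int}

\title[Failure of the Weyl law]{The Weyl law for equivariant symplectic capacities\\ fails on a bounded star-shaped set}
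\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the growth of the Gutt--Hutchings capacities $c_k$. For toric domains the ratio $c_k/k$ is known to converge. We show that it need not converge in general: in every sufficiently large dimension there is a bounded open star-shaped set for which the ratio of $\liminf c_k/k$ to $\limsup c_k/k$ is as small as we like. Consequently, no Weyl law holds uniformly over the smooth star-shaped domains between two suitable fixed balls.

The construction has two parts: 1) a Heisenberg extension built from a Houghton group, which makes an initial range of capacities small; 2) a weak magnetic field built from Thompson's group $V$, which makes all capacities beyond a chosen scale small.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ekeland and Hofer \cite{EH} introduced the first infinite sequence of symplectic capacities. Its Floer-theoretic counterpart $(c_k)_{k\ge1}$ was outlined by Viterbo \cite{V1} and constructed by Gutt--Hutchings \cite{GH}. A basic question about such sequences, raised in \cite{CHLS}, is whether they obey a \emph{Weyl law}, that is, whether
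\[
\lim_{k\to\infty}c_k(U)/k
\]
exists.

The limit exists for convex and concave toric domains \cite{CHLS,GH}, where it equals the Lagrangian capacity \cite{FL}. Irie \cite{I2} derived it for star-shaped toric domains in $\R^4$ from a conjectural chain model. Li--Zhang \cite{LZ} recently treated the capacities defined by the Chiu--Tamarkin complex. They proved that every open toric set in $\R^{2d}$ satisfies
\begin{equation}\label{eq:toric}
ka\le c_k\le (k+d-1)a
\end{equation}
for some $a$, with no regularity assumption on the boundary, and they record the general case as open. We show that without symmetry the answer is negative.

\subsection{Main results}
A \emph{smooth star-shaped domain} is a compact domain whose smooth boundary is transverse to the radial vector field. For an open set $U\ni0$ that is star-shaped about $0$, the capacity $c_k(U)$ is the supremum of the Gutt--Hutchings capacities of the smooth star-shaped domains in $U$.

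\begin{Thm}\label{thm:main}
There is $d_0$ such that for all $d\ge d_0$ and $\eps>0$ there is a bounded open set $U\subset\R^{2d}$, star-shaped about $0\in U$, with
\[
\liminf_{k\to\infty}\frac{c_k(U)}k<\eps,\qquad \limsup_{k\to\infty}\frac{c_k(U)}k>1 .
\]
The same inequalities hold for the closure of $U$.
\end{Thm}

\begin{Coro}\label{cor:smooth}
For $d\ge d_0$ and $\eps>0$ there are two balls $B\subset B'\subset\R^{2d}$ with the following property. For every $j$ there are a smooth star-shaped domain $B\subset W\subset B'$ and integers $j\le k_1<\dots<k_{2j}$ such that $c_{k_i}(W)/k_i$ is alternately larger than $1$ and smaller than $\eps$.
\end{Coro}

So \eqref{eq:toric} fails for smooth star-shaped domains. Even between two fixed balls, the number of large oscillations of $c_k/k$ is unbounded.

\begin{RMK}
We claim no regularity for $\partial U$. Whether $c_k/k$ converges for each \emph{single} smooth star-shaped domain, or for each convex body, is not decided here. Nor do we treat the original Ekeland--Hofer capacities or try to minimize $d_0$.
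\end{RMK}

\subsection{Outline and earlier ideas}
For fiberwise convex subsets of $T^*\R^d$, the capacities are min-max values on the loop space of $\R^d$ (Section \ref{sec:loop}). This is the equivariant form of a theorem of Irie \cite{I1}, and it is our only input from Floer theory.

We then build two fixed compact manifolds. Their fundamental groups contain large lattices of every rank, so that they can imitate spaces of arbitrarily large dimension.

In the first (Section \ref{sec:first}), the class that defines $c_k$ can be killed for every $k$, but only by loops whose length grows faster than $k$. Over this manifold, a disc bundle of small radius $\delta$ has $c_k/k$ small up to a scale depending on $\delta$, and bounded below afterwards.

In the second (Section \ref{sec:second}), a weak magnetic field has no effect below a chosen action level and makes $c_k/k$ small well above it.

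Combining the two gives sets for which $c_k/k$ is bounded below only in a window of indices. We take the fiberwise convex hull of infinitely many of them, with widely separated windows (Section \ref{sec:hull}). Finally we make the result star-shaped (Section \ref{sec:star}).

Several ingredients come from elsewhere. The role of Euler classes of centralizers in equivariant loop homology is due to Burghelea \cite{Bu}. Corollary \ref{cor:good} is a quantitative form of a theorem of Goodwillie \cite{Go}. Its proof, and our length estimates, are in the spirit of the Federer--Fleming deformation and of Gromov's bounds for loop spaces \cite{Gr}. From recent work on the Bass conjecture \cite{OA} we recall the principle that high powers of these Euler classes vanish on short cycles. We use no result from there and prove the special case we need.

\subsection{Convention}
Coefficients are rational and $S^1=\R/\Z$. We write $\Lambda Y$ for the space of $W^{1,2}$ loops, $\ell$ for length, $H^{S^1}_*$ for Borel homology, and $u$ for the generator of $H^2(BS^1)$.

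If $\alpha$ is a homology class carried by constant loops, $\alpha u^{-k}$ denotes $\alpha\otimes[\C P^k]$. We say that $\alpha$ \emph{dies to order $k$} in an $S^1$-pair if $\alpha u^{-k}=0$ there. It then dies to all lower orders.

\section{Capacities of fiberwise convex sets}\label{sec:loop}

For compact $X\subset T^*\R^d$, let $SH_*^{S^1,[0,T)}(X)$ be the direct limit of the filtered equivariant Floer homologies of Hamiltonians that are negative on $X$ and quadratic at infinity; see \cite[\S2]{I1} and \cite{BO}.

Let $B\supset X$ be a cube. For small $T$, the group for $B$ is $H_*(B,\partial B)\otimes H_*(BS^1)$. Define $c_k(X)$ as the infimum of those $T$ for which $[B]\otimes[\C P^{k-1}]$ maps to zero in $SH_*^{S^1,[0,T)}(X)$. This number is monotone in $X$ and invariant under symplectomorphisms of $\R^{2d}$. On smooth star-shaped domains it is the Gutt--Hutchings capacity; see \cite[\S2.5]{I1} and \cite[\S4]{GH}.

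A compact subset of an open star-shaped set $U$ lies in a smooth star-shaped domain inside $U$. Hence $c_k(U)$ is the supremum of $c_k$ over the compact subsets of $U$.

Now let $K$ be compact and fiberwise convex, with projection $D\subset\R^d$. Put
\[
S_K(\gamma)=\int_0^1\max_{p\in K_{\gamma(t)}}p\cdot\dot\gamma(t)\,dt
\]
if $\gamma$ lies in $D$, and $S_K(\gamma)=-\infty$ otherwise. Let $\Lambda_K^a=\{S_K<a\}\subset\Lambda\R^d$, and let $\Lambda_K^{-\infty}$ be the set of loops that leave $D$. Let $\nu\in H_d(\R^d,\R^d\setminus D)$ be the fundamental class.

\begin{Prop}\label{prop:irie}
There is an isomorphism $SH_*^{S^1,[0,T)}(K)\cong H_*^{S^1}(\Lambda_K^T,\Lambda_K^0)$, natural in $T$ and $K$. Moreover,
\[
c_{k+1}(K)=\inf\{T>0\mid \nu\text{ dies to order $k$ in }(\Lambda^T_K,\Lambda_K^0)\}.
\]
\end{Prop}

Without the circle action, and with $\Z/2$ coefficients, the isomorphism is the main theorem of \cite{I1}. It builds on \cite{AS}. For disc cotangent bundles of closed manifolds, the rational equivariant isomorphism is \cite[Theorem 3.1]{V2}. We have not found the present combination in print, so we derive it by running Irie's construction in families. We use the analytic estimates of \cite[\S4]{I1} without reproving them.

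\begin{proof}
Irie's proof has two steps.

In one step he chooses a cofinal sequence of fiberwise convex Hamiltonians $H_j$. The sublevel sets of their Lagrangian actions $S_j$ increase to the sets $\Lambda_K^a$. The $H_j$ may be taken autonomous, and after adding small constants, $0$ and $T$ are regular values of $S_j$. This step is compatible with the circle action.

In the other step, for a nondegenerate perturbation of $H=H_j$, he identifies the filtered Morse complex of the Lagrangian action with the filtered Floer complex. The map counts hybrid trajectories, which consist of a gradient half-line followed by a Floer half-cylinder. It commutes up to homotopy with monotone continuation. With the coherent orientations of \cite{AS} it is defined over $\mathbb Q$. No sign twist occurs, because the base is $\R^d$.

Fix $N$ and the standard Morse function $f$ on $\C P^N$. Choose an $S^1$-invariant family $H_z$, $z\in S^{2N+1}$, of small compactly supported time-dependent perturbations of $H$, as in \cite{BO}. Take it to be nondegenerate over the critical points of $f$ and constant along gradient lines near them.

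The equivariant Floer differential counts a gradient line $z(s)$ together with a Floer cylinder for $H_{z(s)}$. The same recipe with the Legendre transforms of $H_z$ gives a Morse complex. It computes the homology of $(\{S_j<T\},\{S_j<0\})\times_{S^1}S^{2N+1}$.

Define a chain map between the two complexes by counting a line $z(s)$ together with a hybrid trajectory for $H_{z(s)}$. For fixed $z(\cdot)$ this is the hybrid problem with an $s$-dependent, compactly supported perturbation. The broken lines form a compact set, so the a priori bounds are uniform. Small perturbations change the action by less than the distance from $\{0,T\}$ to the critical values of $S_j$. Hence the action window is respected.

Filter both complexes by the Morse index of $f$. On the associated graded complexes our map is a direct sum of copies of Irie's map, so it is a quasi-isomorphism. The homotopies for monotone continuation extend to families in the same way. Letting $N$ and $j$ tend to infinity gives the isomorphism.

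For the cube $B$ and small $T$, both sides have rank one in degree $d+2k$. The class $\nu u^{-k}$ is nonzero there. Indeed, after excision all loops are short, and we can evaluate the Thom class of $\R^d$ on the mean of the loop. So $\nu u^{-k}$ corresponds to a nonzero multiple of $[B]\otimes[\C P^k]$. The formula follows by naturality.
\end{proof}

The rest of the article uses only this formula and the formal properties of $c_k$.

\section{Some topology of loop spaces}

We use two standard facts. If $u^a$ and $u^b$ vanish on two invariant open sets, then $u^{a+b}$ vanishes on their union. If a space maps equivariantly to $W\setminus0$, where $W$ is a complex representation of dimension $a$ with no trivial summand, then $u^a$ vanishes on it.

\begin{Lemma}\label{lem:product}
Suppose that a class $\alpha$ of degree $e$ dies to order $k$ in $(\cX,\cA)$. Let $b\in H^{S^1}_j(\cX',\cA')$ with $j\le2k$. Then $u^e(\alpha\times b)=0$ in the product pair.
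\end{Lemma}

\begin{proof}
Let $H^-$ and $\widehat H$ be the homology of the homotopy fixed points and of the Tate construction of $C_*(\cX,\cA)$. There is an exact sequence
\[
H^{S^1}_{i-1}\to H^-_i\to\widehat H_i\to H^{S^1}_{i-2}.
\]
The class $\alpha$ lifts to $H_e^-$, and $u^{-k-1}\alpha\in\widehat H$ maps to $\alpha u^{-k}=0$. Hence $\alpha=u^{k+1}z+\tau$ with $z\in H^-$ and with $\tau$ coming from $H^{S^1}_{e-1}$. For degree reasons $u^e\tau=0$ and $u^{k+1}b=0$. The cross product $H^-\otimes H^{S^1}\to H^{S^1}$ is $u$-bilinear, so the claim follows.
\end{proof}

For a nonzero function $\phi\ge0$ on $S^1$, let $\tau_\phi$ be the nondecreasing map with
\[
\dot\tau_\phi=\phi\Big/\!\int\phi,\qquad \int_0^1(\tau_\phi(t)-t)\,dt=0 .
\]
It satisfies $\tau_{\phi(\cdot+s)}(t)=\tau_\phi(t+s)-s$.

\begin{Lemma}\label{lem:osc}
Consider the loops in $\R^c$, modulo translation, of length at most $L$ and diameter at least $R$. On this space $u^N=0$ for $N\ge C(L/R+1)$, where $C$ depends only on $c$.
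\end{Lemma}

\begin{proof}
Put $g=\gamma\circ\tau_\phi^{-1}$ with $\phi=|\dot\gamma|+L$. Then $g$ is $2L$-Lipschitz. Its $j$-th Fourier coefficient is a continuous equivariant function of $\gamma$, of weight $j$. If the coefficients $1,\dots,J$ all vanish, Bohr's inequality bounds the diameter of $g$ by a constant times $L/J$. So for $J$ a large multiple of $L/R+1$ they do not all vanish.
\end{proof}

Give $\R^N$ its integer cubical structure. A \emph{rounding} $\rho$ applies the same smooth nondecreasing function to each coordinate. This function equals the nearest integer outside a small neighborhood of $\Z+\frac12$. A rounding maps the $\frac14$-neighborhood of any cubical subcomplex into that subcomplex. On the subcomplex it is homotopic to the identity.

\begin{Lemma}\label{lem:round}
Let $Z$ be a compact oriented $m$-manifold with a free circle action, possibly with boundary. Let $z\mapsto\gamma_z$ be an equivariant family of $\R^N$-valued trigonometric polynomials of degree at most $D$, where $D\ge m$. Put $J=\lfloor m/5\rfloor$.

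After an arbitrarily small perturbation among such families, there are a rounding $\rho$ and a compact invariant set $Z^\circ\subset Z$ with the following properties.
\begin{enumerate}
\item The class $u^J\cap[Z/S^1]$ is represented by a relative cycle in $(Z^\circ,Z^\circ\cap\partial Z)/S^1$.
\item For $z\in Z^\circ$, the loop $\rho\gamma_z$ lies in the $5$-skeleton.
\item For every $z$, rounding increases the variation of each coordinate by at most $4D$. Each coordinate of $\rho\gamma_z$ has variation at most $6D$ over the times when $\rho\gamma_z$ is off the $1$-skeleton.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Delta_e$ be the set of points with at least $e$ coordinates in $\Z+\frac12$. Polynomials of degree $D$ interpolate arbitrary values at $m$ distinct times. So after a generic equivariant perturbation, the set of $(z,t_1,\dots,t_j)$ with distinct $t_i$ and all $\gamma_z(t_i)\in\Delta_e$ has dimension at most $m+j-je$, for $j\le m$. The circle acts freely on this set, so it is empty when $j(e-1)\ge m$. Thus every loop meets $\Delta_2$ at fewer than $m$ times, and $\Delta_6$ at no more than $J$ times.

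Let $Z'$ be the compact set of $z$ for which $\gamma_z$ meets $\Delta_6$. Let $\chi\ge0$ be positive on $\Delta_6$ and supported close to it. Consider the Fourier coefficients $1,\dots,J$ of the measure $\chi(\gamma_z(t))\,dt$.

If the support of $\chi$ is close enough to $\Delta_6$, these coefficients have no common zero on $Z'$. Otherwise a limit of the normalized measures would be a probability measure on at most $J$ points with $J$ vanishing moments. The Vandermonde determinant rules this out. So $u^J$ vanishes on a neighborhood of $Z'$. Taking $Z^\circ$ to be the complement of a smaller neighborhood gives (1). By compactness, (2) holds for every sufficiently sharp rounding.

Each coordinate of $\gamma_z$ has at most $2D$ monotone pieces, and $\rho$ moves coordinates by at most $1$. This gives the first half of (3). For a sharp rounding, the times off the $1$-skeleton lie in $m$ intervals on which each coordinate moves by less than $1$. These intervals contain at most $3D$ monotone pieces, which gives the second half.
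\end{proof}

\begin{Coro}\label{cor:good}
If $M$ is a finite complex and $M\to Y$ is $5$-connected, then $u^{\lfloor(j+1)/5\rfloor}$ annihilates $H_j^{S^1}(\Lambda Y,\Lambda M)$.
\end{Coro}

\begin{proof}
A multiple of any class is represented by an equivariant map $(Z,\partial Z)\to(\Lambda Y,\Lambda M)$ with $Z$ free of dimension $j+1$. The loops lie in a finite pair $(Y_0,M)$, which we realize as a pair of cubical subcomplexes of some $\R^N$. Approximate the loops by Fej\'er means and apply Lemma \ref{lem:round}. The resulting cycle consists of loops in the $5$-skeleton of $Y_0$. This skeleton deforms into $M$ inside $Y$, relative to $M$.
\end{proof}

\section{The first factor: Heisenberg extensions}\label{sec:first}

\subsection{Two groups}
Let a group $\Pi$ act on a set $X$, and let $b:X\times X\to\{-1,0,1\}$ be invariant. Extend $b$ bilinearly. Put $G=\Z^2\wr_X\Pi$, with lamp generators $p_x,q_x$ for $x\in X$.

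Let $\widetilde G$ be the central extension of $G$ by $\Z=\langle z\rangle$ whose lamp subgroup has the law
\begin{equation}\label{eq:heis}
(p,q,t)(p',q',t')=(p+p',\,q+q',\,t+t'+b(p,q')).
\end{equation}
Let $v\in H^2(G)$ be its class. With a suitable sign, $v$ restricts on the lamps to $\sum b(x,y)\,dp_x\wedge dq_y$. We use two instances.

\begin{itemize}
\item[$G_1$:] $\Pi$ is the Houghton group on $X=\mathbb N\times\{1,\dots,6\}$, and $b(x,y)=\delta_{xy}$. This group has type $F_5$ \cite{Br}. It maps onto $\Z^5$, with kernel the finitely supported permutations. The pointwise stabilizer of a finite set is isomorphic to $\Pi$.
\item[$G_2$:] $\Pi$ is Thompson's group $V$, and $X$ is the set of nonempty proper clopen subsets of the Cantor set. We put $b(x,y)=1$ if $x\subset y$, $b(x,y)=0$ if $x\cap y=\varnothing$, and $b(x,y)=-1$ otherwise. The group $V$ has type $F_\infty$ \cite{Br}. The stabilizer of a tuple is a finite power of $V$.
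\end{itemize}

By \cite[Theorem B]{BCK}, $\Z^2\wr_X\Pi$ has type $F_m$ if $\Pi$ has type $F_m$ and acts on each $X^i$, $i\le m$, with finitely many orbits and with stabilizers of type $FP_{m-i}$. So $G_1$, $G_2$ and their extensions have type $F_5$. In both cases $\Pi$ is transitive on $X$.

We also use surgery below the middle dimension \cite[Theorem 1.2]{W}. Let $2r\le n$, and let $Y$ be connected with finite $r$-skeleton. Then any map from a framed $n$-manifold to $Y$ is framed bordant, relative to the boundary, to an $r$-connected map.

\subsection{The manifold $M_1$}
Fix a large integer $n$. Let $(\mathbb D,\mathbb S)$ be the disc and circle bundles with Euler class $v$ over $T^{n-2}\times BG_1$. Let $\alpha\in H_n(\mathbb D)$ be the class of $T^{n-2}\times T^2_x$, where $T^2_x$ is the torus of $\langle p_x,q_x\rangle$. It does not depend on $x$, since these subgroups are conjugate.

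Remove a ball from this torus and send the boundary sphere to a point of $\mathbb S$. Perform surgery on the boundary over $\mathbb S$, and then on the interior. We obtain a compact framed manifold and a map
\[
(M_1,\partial M_1)\to(\mathbb D,\mathbb S).
\]
It is $5$-connected on $M_1$ and on $\partial M_1$, and it sends $[M_1]$ to the image of $\alpha$.

Fix a Riemannian metric on $M_1$. Fix also a smooth function $h:M_1\to[0,3]$ such that $\{h>0\}$ is an open collar, with level sets parallel to $\partial M_1=\{h=3\}$. We may assume that the collar maps to $\mathbb S$.

The space $\mathbb S$ is aspherical and $z^j$ is central. So the component of $\Lambda\mathbb S$ in the class $z^j$ is equivalent to the space of $j$-fold fibers. Its Borel construction is therefore the circle bundle over $\mathbb D\times BS^1$ with Euler class $v-ju$, for a suitable sign of $j$. In particular,
\begin{equation}\label{eq:vju}
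v=ju\quad\text{on this component.}
\end{equation}
Here we use that the contractible loops in an aspherical space have the same Borel homology as the constant loops.

\begin{Prop}\label{prop:M1dies}
The class $[M_1]$ dies to every order in $(\Lambda M_1,\Lambda\partial M_1)$.
\end{Prop}

\begin{proof}
Let $Q=T^{n-2}\times T^2_{x_1}\times\dots\times T^2_{x_s}\to\mathbb D$. For $j\ne0$, the class
\[
\sum_{a=0}^s j^{-a}\,(v^a\cap[Q])\,u^{-a}
\]
is annihilated by $v-ju$. By the Gysin sequence, its image in $H_*^{S^1}(\Lambda\mathbb D)$ comes from $\Lambda\mathbb S$. Take $j=1,\dots,s+1$ and invert the Vandermonde matrix. It follows that each term of the sum comes from $\Lambda\mathbb S$. The term with $a=s-1$ is a nonzero multiple of $\alpha u^{-(s-1)}$. So $\alpha$ dies to every order in $(\Lambda\mathbb D,\Lambda\mathbb S)$.

Thus $[M_1]u^{-k}$ comes from the total cofiber of the square formed by $\Lambda\partial M_1$, $\Lambda M_1$, $\Lambda\mathbb S$ and $\Lambda\mathbb D$, in degree $n+2k+1$. Apply Corollary \ref{cor:good} to $M_1\to\mathbb D$ and to $\partial M_1\to\mathbb S$. This shows that $u^a$ annihilates that group for some $a\le\frac25(n+2k+2)$. So $[M_1]$ dies to order $k-a$, and $k-a\to\infty$.
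\end{proof}

The next statement says that short loops do not suffice.

\begin{Prop}\label{prop:M1lives}
There is a constant $C$, and for each $\delta>0$ a number $N(\delta)$, with the following property. Let $\cS$ be the space of contractible loops in $M_1$ of length less than $2T/\delta$. Let $\cS_\partial\subset\cS$ consist of those that lie in the collar. Then for some $N\le CT+N(\delta)$ there is a class in $H^*_{S^1}(\cS,\cS_\partial)$ that pairs nontrivially with $[M_1]u^{-N}$.
\end{Prop}

\begin{proof}
A loop in $\cS_\partial$ represents some $z^j\in\pi_1\mathbb S$. Split $\cS_\partial=\cS_0\sqcup\cS_1$ according to whether $j=0$ or $j\neq0$.

The Thom class of $(\mathbb D,\mathbb S)$ times the volume class of $T^{n-2}$ defines a class $\tau\in H^n_{S^1}(\cS,\cS_0)$. On constant loops it evaluates to $\pm1$ on $[M_1]$. If $u^N=0$ on $\cS_1$, then $u^N\tau$ lifts to $H^*_{S^1}(\cS,\cS_\partial)$, and any lift has the required pairing. It remains to find $N$.

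Let $\widehat M\to M_1$ be the covering defined by $G_1\to\Z^5$. Let $\phi:\widehat M\to\R^5$ lift a smooth classifying map $M_1\to T^5$. The map $\phi$ is proper and Lipschitz, and every loop in $\cS_1$ lifts to $\widehat M$.

Consider first the loops whose $\phi$-image has diameter greater than $1/\delta$. By Lemma \ref{lem:osc}, a power $u^a$ with $a\le C(T+1)$ vanishes on them, and $C$ does not depend on $\delta$.

Now consider those of diameter less than $2/\delta$. The mean of the $\phi$-image is a well-defined point of $T^5$. Cover $T^5$ by $32$ open cubes. Over each cube, the loops lift continuously to a fixed compact connected submanifold of $\widehat M$, which depends only on $\delta$.

The fundamental group of this submanifold has finitely generated image $G'$ in $\ker(G_1\to\Z^5)$. Hence $G'$ lies in a subgroup $\Z^{2s}\rtimes\mathfrak S_s$, with $s=s(\delta)$, and $v^{s+1}=0$ on $BG'$. Our loops are trivial in $G'$, so $v^{s+1}$ vanishes on them. Since $j\ne0$, equation \eqref{eq:vju} gives $u^{s+1}=0$ over each cube. So $N=a+32(s+1)$ works.
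\end{proof}

\section{The second factor: a magnetic field}\label{sec:second}

\subsection{The manifold $M_2$}
Choose a closed Riemannian manifold $P_0$ with a $5$-connected map to $BG_2$. Let $P\to P_0$ be the circle bundle with Euler class $v$, and let $\theta$ be a connection form. Over the universal cover $\widetilde P_0$ the bundle is trivial, and we write $\theta=d\zeta+\lambda_0$ there.

For a contractible loop $x$ in $P_0$, put $A(x)=\int\lambda_0$, integrated over a lift of $x$. A contractible loop in $P$ that lies over $x$ has $\int\theta=A(x)$.

\begin{Lemma}\label{lem:iso}
There is $C_1$ such that $|A(x)|\le C_1\,\ell(x)^2$.
\end{Lemma}

\begin{proof}
For $\ell(x)\le1$ this is a local estimate. Otherwise lift $x$ horizontally and close it by a vertical arc of length less than one. The resulting loop represents $z^j\in\pi_1P=\widetilde G_2$, with $|j|\ge|A(x)|-1$. The word length of $z^j$ is at most a constant times $\ell(x)$. Since $|b|\le1$, the law \eqref{eq:heis} bounds $|j|$ by a constant times the square of that word length.
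\end{proof}

Let $\Sigma$ be a regular neighborhood of the $5$-skeleton of $T^n$, embedded in $\R^{11}$. It has a $5$-connected map to $T^n$. We now fix $n$ with $n>2\dim(\Sigma\times P)+2$.

Surgery on $T^n\times\pt$ gives a closed framed $n$-manifold $M_2$, with a map $f:M_2\to T^n\times P$ that is $(\dim(\Sigma\times P)+1)$-connected. By general position, $\Sigma\times P\to T^n\times P$ lifts up to homotopy to an embedding $\Sigma\times P\subset M_2$. After a homotopy, $f$ is smooth and its $P$-component restricts to the projection on $\Sigma\times P$.

We pull $\theta$ back to $M_2$. For a loop in $M_2$, we write $x$ for its image in $P_0$. Choose a metric on $M_2$ so small that on $\Sigma\times P$ every tangent vector $w$ satisfies
\begin{equation}\label{eq:metric}
|w|\le\tfrac12\bigl(|w_\Sigma|+|w_{P_0}|+|\theta(w)|\bigr).
\end{equation}

\begin{Lemma}\label{lem:bordism}
There is $C$ with the following property. For $k\ge1$, let $\cN_k$ be the space of loops in $\Sigma=\Sigma\times\pt$ of length at most $Ck$. There is $b\in H^{S^1}_{n+2k}(\cN_k)$ that is homologous to $[M_2]u^{-k}$ among loops in $M_2$ of length at most $Ck$.
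\end{Lemma}

\begin{proof}
Let $W\to T^n\times P$ be the bordism from $M_2$ to $T^n\times\pt$. Realize $W$ as a cubical subcomplex of some $\R^N$, with $M_2$ and $T^n$ as subcomplexes. By the connectivity of $f$, there is a map $\lambda:W^{(5)}\cup M_2\to M_2$ that is homotopic to the identity on $M_2$ and sends $(T^n)^{(5)}$ into $\Sigma$. We may take $\lambda$ to be the restriction of a smooth map.

Apply Lemma \ref{lem:round} to the constant loops parametrized by $Z=W\times S^{2k'+1}$, where $k'=2k+n$ and $D=\dim Z$. Then $J\le k'-k$. The perturbed loops have tiny oscillation and degree $O(k)$, so the rounded loops have length $O(k)$.

Compose with $\lambda$ and take the boundary of the cycle in Lemma \ref{lem:round}(1). This gives a homology between a class in $\cN_k$ and a class carried by the boundary component $M_2\times S^{2k'+1}$. Over that component we can undo the perturbation linearly, keeping lengths $O(k)$. So the second class is $[M_2]u^{-(k'-J)}$. Finally, cap with $u^{k'-J-k}$.
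\end{proof}

\subsection{Large families of short loops}
Let $N_1,N_2,\dots$ be powers of two, to be chosen one at a time. Reserve pairwise disjoint proper clopen sets, one for each index $g$. Let $(s_{ab})$ be a Hadamard matrix of size $N_g$.

Inside the $g$-th clopen set, choose disjoint $x_1,\dots,x_{N_g}\in X$. Choose $y_b\in X$ there that contains $x_a$ if $s_{ab}=1$, and contains only a proper nonempty part of $x_a$ if $s_{ab}=-1$. Then $b(x_a,y_b)=s_{ab}$, and elements with different $g$ pair to zero.

All the $p_x$ are conjugate, and so are all the $q_x$. Hence there is a constant $C_0$, independent of $g$, such that for $R_g$ large the elements $p_{x_a}^{R_g}$ and $q_{y_b}^{R_g}$ are represented by based loops in $P_0$ of length at most $C_0R_g$.

These elements commute. So for each $h$ they define a map $\lambda_h$ from the $5$-skeleton of the torus $\prod_{g\le h}T^{2N_g}$ to $P_0$. We choose $\lambda_h$ to extend $\lambda_{h-1}$ and to be the restriction of a smooth map. We also arrange that it has speed at most $2C_0R_g$ on the edges of the $g$-th block. The class $\lambda_h^*v$ is represented by the constant form
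\[
\omega=\sum_{g\le h}R_g^2\sum_{a,b}s_{ab}\,dp_a\wedge dq_b .
\]

\begin{Prop}\label{prop:family}
There are a constant $C_2$ depending only on $C_0$, and constants $B_h$ depending only on $\lambda_h$, with the following property. Let $k\ge\max(2,N_1,\dots,N_j)$, and let $\bar a_1,\dots,\bar a_j>0$ be arbitrary. Then $[\pt]$ dies to order $k$ in a compact invariant pair $(\cX,\cA)$ in $\Lambda\widetilde P_0$. Every $x\in\cX$ satisfies
\begin{equation}\label{eq:family}
\frac{\ell(x)}k\le C_2\sum_{g\le h}N_g^{-1/4}a_g+B_h,\qquad
\Bigl|\frac{A(x)}k-|a|^2\Bigr|\le B_h(1+|a|)
\end{equation}
for some $h\le j$ and some $a=(\bar a_1,\dots,\bar a_{h-1},a_h)$ with $0\le a_h\le\bar a_h$. For $x\in\cA$ this holds with $h=j$ and $a_j=\bar a_j$.
\end{Prop}

\begin{proof}
Consider one block, and drop the index $g$. The matrix $(s_{ab})/\sqrt N$ is orthogonal. So the block is isometric to $\C^N$ in such a way that $\omega$ is $R^2\sqrt N$ times the standard form.

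Put $F=\lceil(2k+1)/N\rceil\le4k/N$. Label the coordinates of $z\in S^{4k+1}\subset\C^{2k+1}$ by distinct pairs $(a,f)$ with $a\le N$ and $1\le f\le F$. Let $\xi(z)$ be the positive multiple of
\[
\sum_{(a,f)}(z_{a,f})^f\,e^{2\pi ift}\,e_a
\]
that has $\omega$-area $k$. This family is equivariant.

If $c_f$ are the Fourier coefficients of $\xi$, then $k=\pi R^2\sqrt N\sum f|c_f|^2$. Therefore
\[
\|\dot\xi\|_{L^2}^2\le4\pi^2F\sum f|c_f|^2\le16\pi k^2R^{-2}N^{-3/2}.
\]
The sum of the variations of the $2N$ coordinates is at most $\sqrt{2N}\|\dot\xi\|_{L^2}$. Multiplied by $2C_0R$, it is at most $C_2N^{-1/4}k$.

Now take $Z=[0,j]\times S^{4k+1}$ and the loops $\sum_ga_g\xi_g(z)$. On the interval $[h-1,h]$ the amplitude $a_h$ increases from $0$ to $\bar a_h$. Apply Lemma \ref{lem:round} with $D=m=4k+2$, so that $J\le k$. Then compose with the lift of $\lambda_j$ to universal covers. Let $\cX$ be the image of $Z^\circ$, and let $\cA$ be the image of its part over the endpoint $j$.

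Over the endpoint $0$ all loops round to the origin. So $[\pt]$ dies to order $2k-J\ge k$ in $(\cX,\cA)$.

On $[h-1,h]$, the blocks beyond $h$ round to zero, so only $\lambda_h$ is involved. The length bound in \eqref{eq:family} follows from Lemma \ref{lem:round}(3). We use the bound $2C_0R_g$ on edges and a Lipschitz constant of $\lambda_h$ elsewhere.

The unrounded loop has $\omega$-area $k|a|^2$. Rounding moves points a bounded distance, and $\lambda_h^*d\theta-\omega$ has a periodic primitive. So each of the two steps changes the area by at most a constant times the lengths involved, which are $O(k(1+|a|))$. This gives the area bound.
\end{proof}

\section{A fiberwise convex counterexample}\label{sec:hull}

\subsection{The sets}
The manifold $M_1\times M_2$ is framed. So for all large $d$, with $c=d-2n$, the product $\widehat D=M_1\times M_2\times[-3,3]^c$ embeds in $\R^d$. We may assume that the last coordinate $y_c$ of the cube is the last coordinate of $\R^d$, and that the embedding is a product in that direction.

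Write the points of $\widehat D$ as $(m_1,m_2,y)$. Put $D_r=\{h\le r,\ |y|_\infty\le r\}$. We will choose decreasing null sequences $\delta_i$, $\sigma_i$ and $\eta_i$, with $\eta_i\le\sigma_i$ and $\delta_i\le1$. Set
\[
L_0=|\dot h|+\sum_a|\dot y_a|,\qquad
L_i=\delta_i|\dot m_1|+\sigma_i|\dot x|+\eta_i\bigl(|\dot m_2|-\theta(\dot m_2)\bigr).
\]
Define compact fiberwise convex sets by their support functions:
\begin{align*}
K&\text{ lies over }D_2,&&\text{with support function }L_0+\sup_{i\ge1}L_i;\\
K_i&\text{ lies over }D_1,&&\text{with support function }\tfrac12\bigl(L_0+\delta_i|\dot m_1|+\sigma_i|\dot x|\bigr)-\eta_i\theta(\dot m_2).
\end{align*}
The function $L_0+L_i$ exceeds the support function of $K_i$ by a norm. Hence $K_i\subset\Int K$. Since $L_i\to0$, every fiber of $K$ over $D_2$ contains $0$. We have $K=K'\times[-2,2]\times[-1,1]$ for a set $K'\subset T^*\R^{d-1}$.

The parameters will be related by
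\begin{equation}\label{eq:eta}
\eta_i=\frac{\sigma_i^2}{32\,C_1T_i}
\end{equation}
for certain numbers $T_i\ge1$.

\subsection{Lower bounds}
\begin{Prop}\label{prop:lower}
There is a constant $C_3$, independent of all the parameters, such that $c_k(K_i)\ge T_i$ whenever $k\ge C_3T_i+N(\delta_i)$.
\end{Prop}

\begin{proof}
Drop the index $i$ from the parameters, and put $\ell_*=8T/\sigma$. Write $\ell_0=\int L_0$. Consider a loop in $D_1$ that is contractible in $\widehat D$ and has $\ell(x)\le\ell_*$. Lemma \ref{lem:iso} and \eqref{eq:eta} give
\begin{equation}\label{eq:coercive}
S_{K_i}\ge\tfrac12\bigl(\ell_0+\delta\,\ell(m_1)\bigr)+\tfrac14\sigma\,\ell(x).
\end{equation}

Let $\cY$ be the open set of contractible loops in $\Int\widehat D$ with $\ell(x)<\ell_*$ and $\ell_0+\delta\,\ell(m_1)<2T$. Let $\cY_0\subset\cY$ consist of those that leave $D_1$. By \eqref{eq:coercive}, the set $\cC=\Lambda^T_{K_i}\cap(\cY\setminus\cY_0)$ is closed in $\Lambda^T_{K_i}$ and disjoint from $\Lambda^0_{K_i}$. Excision gives a map
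\[
H_*^{S^1}(\Lambda^T_{K_i},\Lambda^0_{K_i})\to H_*^{S^1}(\Lambda^T_{K_i},\Lambda^T_{K_i}\setminus\cC)\to H_*^{S^1}(\cY,\cY_0),
\]
which is compatible with constant loops. So it suffices to detect $\nu u^{-k}$ in the last group.

Cover $\cY$ by two open sets. Let $\cO$ be the set where the loop $(h,y)$ has $\ell^\infty$-diameter greater than $\frac15$, and let $\cO'$ be the set where it has diameter less than $\frac14$.

By Lemma \ref{lem:osc}, for some $a\le CT$ the class $u^a$ lifts to a class $\beta\in H^*_{S^1}(\cY,\cO)$.

A loop in $\cO'\cap\cY_0$ either has $m_1$ in the collar, or has a mean $\bar y$ with $|\bar y|_\infty>\frac12$. Let $\beta'\in H^*_{S^1}(\cO',\cO'\cap\cY_0)$ be the product of the following three classes:
\begin{itemize}
\item the class from Proposition \ref{prop:M1lives}, pulled back by $m_1$;
\item the Thom class of $\R^c$, pulled back by $\bar y$;
\item the volume class of $T^n$, pulled back by the mean of the contractible loop in $T^n$ determined by $f\circ m_2$.
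\end{itemize}
The map $M_2\to T^n$ has degree one. So $\beta'$ pairs nontrivially with $\nu u^{-N}$, where $N\le CT+N(\delta)$.

By excision, $\beta\beta'$ defines a class on $(\cY,\cO\cup\cY_0)$, and hence on $(\cY,\cY_0)$. On constant loops it equals $u^a\beta'$. So it pairs nontrivially with $\nu u^{-(a+N)}$, and Proposition \ref{prop:irie} finishes the proof.
\end{proof}

\subsection{Upper bounds}
Let $\nu'$ be the fundamental class for $K'$.

\begin{Prop}\label{prop:upper}
Given $\eps>0$, the parameters can be chosen so that $T_i\ge\max(i,N(\delta_i))$ and the following holds. There are integers $k_j\to\infty$ such that $\nu'$ dies to order $k_j-d$ in $(\Lambda_{K'}^{5\eps k_j},\Lambda_{K'}^{-\infty})$.
\end{Prop}

\begin{proof}
\emph{Step 1: an estimate for the action.}
Take a loop $\gamma$ in $M_1\times[-3,3]^{c-1}$ along which $h$ and $y$ are constant. Take also a loop $s$ in $\Sigma$ and a loop $x$ in $\widetilde P_0$. Put
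\[
\phi=\frac{|\dot x|+1}{\ell(x)+1},\qquad \phi'=\frac{|\dot\gamma|+1}{\ell(\gamma)+1},\qquad w=\tfrac12A(x)(\phi+\phi').
\]
Since $\int w=A(x)$, there is a unique periodic function $\zeta$ of mean zero with $\dot\zeta+\lambda_0(\dot x)=w$. The pair $(x,\zeta)$ projects to a loop $\hat x$ in $P$. Define $\Psi(\gamma,s,x)$ to be the loop with components $\gamma$ and $(s,\hat x)\in\Sigma\times P\subset M_2$. The map $\Psi$ is continuous and equivariant.

Let $g(A)=A/4$ for $A\ge0$ and $g(A)=3A/4$ for $A<0$. Put
\[
E_i=2\sigma_i(\ell(x)+1)-\eta_i\,g(A(x)),\qquad E_i'=\delta_i(\ell(\gamma)+1)-\eta_i\,g(A(x)).
\]
We have $\frac12|w|-w=-g(A)(\phi+\phi')$. By \eqref{eq:metric}, this gives the pointwise bound $L_i\le\phi E_i+\phi'E_i'+\eta_1|\dot s|$. As $\int\phi=\int\phi'=1$, we obtain
\begin{equation}\label{eq:action}
S_{K'}(\Psi(\gamma,s,x))\le\sup_iE_i+\sup_iE_i'+\eta_1\ell(s).
\end{equation}

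\emph{Step 2: the choice of parameters.}
We take $\sigma_1$ so small that two things hold for all $k$. The homology in Lemma \ref{lem:bordism}, with the other components constant, has action at most $\eps k$. Also $\eta_1\ell(s)\le\eps k$ on $\cN_k$.

At stage $h$ we make the following choices in order. Each respects the smallness conditions imposed at earlier stages.
\begin{enumerate}
\item[(a)] Choose $\delta_h$, and then $T_h\ge\max(h,N(\delta_h))$.

\item[(b)] Choose $N_h$ with $256\,C_1C_2^2\,T_hN_h^{-1/2}\le\eps/2$. Fix $\lambda_h$, and with it $B_h$.

\item[(c)] If $h>1$, choose $\bar a_{h-1}$ so large that \eqref{eq:family} at index $h$ implies $E_i\le0$ for all $i<h$ and all $a_h\ge0$. This is possible because $A/k$ grows quadratically in $|a|$, while $\ell/k$ grows at most linearly.

\item[(d)] Choose $\sigma_h$, and define $\eta_h$ by \eqref{eq:eta}. We take $\sigma_h$ so small that \eqref{eq:family} implies $E_h\le\eps k$ in two situations: at every index $h'<h$ with $a_{h'}\le\bar a_{h'}$, and at index $h$ with any $a_h\ge0$.

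In the first situation $\ell/k$ and $|A|/k$ are bounded, so this is possible. In the second there is a constant $B$, independent of $\sigma_h$ and $k$, with
\[
\frac{E_h}k\le2C_2\sigma_hN_h^{-1/4}a_h-\frac{\eta_ha_h^2}8+B\sigma_h
\le\frac{8C_2^2\sigma_h^2}{\eta_h\sqrt{N_h}}+B\sigma_h\le\frac\eps2+B\sigma_h .
\]

\item[(e)] Choose $k_h\ge\max(N_1,\dots,N_h,\,h+2d,\,1/\eps)$. Let $\mu$ be the relative fundamental class of $M_1\times[-3,3]^{c-1}$.

By Proposition \ref{prop:M1dies}, $\mu$ dies to order $k_h$ in a pair $(\cE_h,\cE_h^0)$ of the following kind. The loops in $\cE_h$ have bounded length, and $h$ and $y$ are constant along them. The subset $\cE_h^0$ consists of those lying outside the base of $K'$. To obtain this pair, place the bounding chain in the closed complement of the collar, and push its boundary through the parallel level sets.

Apply Proposition \ref{prop:family} with $k=k_h$, with the amplitudes $\bar a_1,\dots,\bar a_{h-1}$, and with a last amplitude $a_h^*$. Call the resulting pair $(\cX_h,\cA_h)$. Take $a^*_h$ so large that $E_i'\le0$ on $\cE_h\times\cA_h$ for all $i\le h$.

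Finally, require all later $\delta_i$ and $\sigma_i$ to be so small that $E_i\le1$ and $E_i'\le1$ on $\cE_h\times\cX_h$ for $i>h$.
\end{enumerate}

Fix $j$ and put $k=k_j$. By (c), (d) and (e), we have $\sup_iE_i\le\eps k$ on $\cX_j$. For constant $\gamma$ we have $E_i'\le1+E_i$. On $\cE_j\times\cA_j$ we have $\sup_iE_i'\le1$. So \eqref{eq:action} shows that $\Psi$ maps both
\[
\{\text{constant loops}\}\times\cN_k\times\cX_j\qquad\text{and}\qquad\cE_j\times\cN_k\times\cA_j
\]
into $\Lambda^{5\eps k}_{K'}$. It maps triples with $\gamma\in\cE_j^0$ into $\Lambda_{K'}^{-\infty}$.

\emph{Step 3: killing the class.}
We have $\nu'=\mu\times[M_2]$. By Lemma \ref{lem:bordism},
\[
\nu'u^{-(k-n)}=\Psi_*(\mu\times b\times[\pt])
\]
for a class $b$ on $\cN_k$ of degree at most $2k$.

The class $[\pt]$ dies to order $k$ in $(\cX_j,\cA_j)$. So by Lemma \ref{lem:product}, $b\times[\pt]$ comes from a class $b'\in H_*^{S^1}(\cN_k\times\cA_j)$. Thus $\nu'u^{-(k-n)}=\Psi_*(\mu\times b')$.

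The class $\mu$ dies to order $k$ in $(\cE_j,\cE_j^0)$. By Lemma \ref{lem:product} again, $u^{\deg\mu}(\mu\times b')=0$. Since $n+\deg\mu=d-1$, the proposition follows.
\end{proof}

\section{A star-shaped counterexample}\label{sec:star}

Fix $0<\eps<1$ and the parameters of Proposition \ref{prop:upper}. Let
\[
\mathbb B=\{|q|<R,\ |p|<R\}\subset T^*\R^{d-1},
\]
with $R$ so large that $K'\subset\mathbb B$. Put
\[
U_0=\Int K\ \cup\ \bigl(\mathbb B\times(-\eps,\eps)^2\bigr),\qquad
K^+=K\ \cup\ \bigl(\overline{\mathbb B}\times[-\eps,\eps]\times[-1,1]\bigr).
\]
The set $K^+$ is compact and fiberwise convex. We have $K_i\subset U_0$ and $\overline{U_0}\subset K^+$.

\begin{Lemma}\label{lem:plus}
For every $j$, we have $c_{k_j-2d}(K^+)\le11\,\eps k_j$.
\end{Lemma}

\begin{proof}
Put $k=k_j-d-1$. For $z\in S^{2k+1}$, let $f_z$ be the positive multiple of $\operatorname{Re}\sum_{a=1}^{k+1}z_a^ae^{2\pi iat}$ whose oscillation is $3\eps$. Its length is at most $6\eps(k+1)$.

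The loops $y=s+f_z$, with $|s|\le3$, define a class $b$ of degree $2k+1$, relative to the loops that leave $[-2,2]$. Each of them spends some time in $\{|y|>\eps\}$.

Let $\chi\ge0$ be a smooth function that is positive exactly on $\{|y|>\eps\}$. Define
\[
\Phi(\gamma,y)=(\gamma\circ\tau_{\chi(y)},\,y),\qquad\gamma\in\Lambda\R^{d-1}.
\]
This map is continuous and equivariant, and its first component moves only while $|y|>\eps$. Hence
\[
S_{K^+}(\Phi(\gamma,y))\le S_{K'}(\gamma)+\ell(y).
\]
The left side is $-\infty$ if $\gamma$ leaves the base of $K'$, or if $y$ leaves $[-2,2]$.

Shrinking $f_z$ linearly to zero shows that $\nu u^{-k}=\Phi_*(\nu'\times b)$ in $(\Lambda_{K^+}^{T},\Lambda^0_{K^+})$, where $T=11\eps k_j$. By Proposition \ref{prop:upper} and Lemma \ref{lem:product}, $u^{d-1}(\nu'\times b)=0$. So $\nu$ dies to order $k_j-2d$ in this pair. Now apply Proposition \ref{prop:irie}.
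\end{proof}

\begin{Lemma}\label{lem:star}
If $R$ is large, some symplectomorphism of $\R^{2d}$ maps $U_0$ to a set that contains $0$ and is star-shaped about $0$.
\end{Lemma}

\begin{proof}
Let $Y=\frac12\chi(|q|)\,q$ on $\R^{d-1}$, where $\chi$ is nondecreasing. We take $\chi=0$ on a ball containing the base of $K'$, and $\chi=1$ for $|q|\ge R/2$. For large $R$ we can arrange $\|DY\|\le\frac34$.

Let $\widehat Y$ be the cotangent lift of $Y$, and let $(y,p_y)$ be the last two coordinates. Then
\[
Z=p\,\partial_p+\widehat Y+\tfrac12(y\,\partial_y+p_y\,\partial_{p_y})
\]
is a complete Liouville field. In backward time $|q|$ does not increase, while $p$, $y$ and $p_y$ decay exponentially. Over the base of $K'$, the flow only rescales $p$, $y$ and $p_y$, and the fibers of $K'$ are convex and contain $0$. So $U_0$ is invariant under the backward flow. Moreover, this flow eventually carries every compact set into $\mathbb B\times(-\eps,\eps)^2$.

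Let $Z_0$ be the radial Liouville field. All convex combinations of $Z$ and $Z_0$ point out of all large spheres. By stability of Liouville structures \cite[Proposition 11.8]{CE}, there is a symplectomorphism $\psi$ with $\psi_*Z=Z_0$ outside a round ball $B$ centered at $0$.

Put $\psi_t=\varphi_{Z_0}^{-t}\circ\psi\circ\varphi_Z^t$, where $\varphi$ denotes the flows. This is again a symplectomorphism, and it carries $Z$ to $Z_0$ outside the ball $\varphi^{-t}_{Z_0}(B)$. The preimage of that ball is $\varphi_Z^{-t}(\psi^{-1}B)$, which lies in $U_0$ for large $t$. So $\psi_t(U_0)$ contains the ball. A radial segment from a point of $\psi_t(U_0)$ towards $0$ stays in $\psi_t(U_0)$ until it enters the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $U$ be the image of $U_0$ given by Lemma \ref{lem:star}. By monotonicity and invariance,
\[
c_k(K_i)\le c_k(U)\le c_k(\overline U)\le c_k(K^+)\qquad\text{for all }i,k .
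\]
We have $T_i\ge N(\delta_i)$ and $T_i\to\infty$. So Proposition \ref{prop:lower} gives $\limsup c_k(U)/k\ge1/(C_3+2)$. Lemma \ref{lem:plus} gives $\liminf c_k(\overline U)/k\le11\eps$. The constant $C_3$ does not depend on $\eps$. Rescaling $U$ and renaming $\eps$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Choose balls with $B\subset U\subset B'$, where $B$ is closed. Choose indices $j\le k_1<\dots<k_{2j}$ at which $c_k(U)/k$ is alternately larger than $1$ and smaller than $\eps$. Every sufficiently large smooth star-shaped domain $W\subset U$ contains $B$ and satisfies the finitely many lower bounds. It satisfies the upper bounds by monotonicity.
\end{proof}

\end{document}
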